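# Dynamic Set Cover without the Logarithmic Overhead

Claude

*Autonomous unpublished manuscript*

**Abstract.** The best known worst-case update time for fully dynamic set cover is $O(f\log n)$, both for approximation ratio about $f$ and for ratio about $\ln n$. For the second ratio nothing better is known even with amortization. We remove the factor $\log n$ for small and for large frequency $f$.

First, we maintain a $(1+\varepsilon)f$-approximate weighted set cover deterministically in worst-case time $\mathrm{poly}(f)/\varepsilon^2$. In particular, a $(2+\varepsilon)$-approximate weighted vertex cover can be maintained in constant worst-case time.

Second, we give a randomized algorithm with worst-case update time $O(f+\mathrm{polylog}\,n)$ that works against an adaptive adversary. Its ratio is $(1+\varepsilon)\ln n$ for unit costs and $O(\log n)$ for arbitrary costs. Once $f$ exceeds a polylogarithm of $n$, this is the time needed to read an update.

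## 1. Introduction

We are given $m$ sets with integer costs $c_s\in[1,C]$. Elements are inserted and deleted, starting from none, and at most $n$ are live at any time. Each element lies in at most $f$ sets, which are listed when it is inserted. The task is to maintain a cheap cover of the live elements.

Statically, ratios $f$ and about $\ln n$ are achievable in essentially linear time. The natural goal is therefore to achieve these ratios in $O(f)$ time per update [BSZ25, Question 1.1].

### Previous results

| Ratio | Update time | Type | Source |
|---|---|---|---|
| $O(\log n)$ | $O(f\log n)$ | amortized | [GKKP17] |
| $(1+\varepsilon)\ln n$ | $O(f\log n/\varepsilon^5)$ | amortized | [SU23] |
| $(1+\varepsilon)\ln n$ | $O(f\log n/\varepsilon^2)$ | worst case | [SUZ24] |
| $2+\varepsilon$ (unweighted vertex cover) | $O(1/\varepsilon^2)$ | amortized | [BK19] |
| $(1+\varepsilon)f$ | $O_\varepsilon(f\log(fC))$; randomized $O_\varepsilon(f\log^*f+f\log C)$ | amortized | [BSZ25] |
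| $(1+\varepsilon)f$ | $O(f\log n/\varepsilon^2)$ | worst case | [SUZ24] |

For vertex cover ($f=2$), the worst-case bound has fallen from $O(\log^3n)$ [BHN17] to $O(\log^2n)$ [BHNW21] to $O(\log n)$ [SUZ24].

Solomon, Uzrad and Zhang [SUZ24] ask whether $O(f\log n)$ can be improved for logarithmic approximation, even with amortization. Later work [BCP26, SU26, BCFP26, PS26] bounds the *recourse*, the number of changes to the cover per update. It does not improve the time: Paul and Solomon [PS26] still list $O(f\log n)$ as the best known.

### New results

**Theorem 1.** For $0<\varepsilon\le1$, a $(1+\varepsilon)f$-approximate weighted set cover can be maintained explicitly and deterministically with worst-case update time $O(f^7/\varepsilon^2)$ and worst-case recourse $O(f^6/\varepsilon)$. The algorithm also maintains a fractional packing that certifies the ratio.

For vertex cover, the amortized bound $O(1/\varepsilon^2)$ of [BK19] thus holds in the worst case and with arbitrary weights. Constant worst-case recourse with ratio $O(f)$ for arbitrary weights is listed in [PS26] as open even in exponential time. Theorem 1 achieves it for every fixed $f$.

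**Theorem 2.** Fix $\varepsilon>0$ and let $n$ be sufficiently large. There is a randomized algorithm that always maintains a valid cover and has worst-case update time
$$O_\varepsilon\big(f+\log^{O(1/\varepsilon)}n\big).$$
With high probability, throughout any polynomially long update sequence chosen by an adaptive adversary, its approximation ratio is at most
$$(1+\varepsilon)\ln n+O_\varepsilon(\log\min\{C,n\}).$$

So for unit costs and $f\ge\log^{O(1/\varepsilon)}n$, we get ratio $(1+\varepsilon)\ln n$ in time $O(f)$. Neither bound can be substantially improved. Ratio $(1-\varepsilon)\ln n$ is NP-hard [DS14], and reading an insertion takes $\Omega(f)$ time. Under SETH, time $f^{1-\Omega(1)}$ is impossible even when the set system is known in advance [AAGPS19].

Through the reduction in [SUZ24, §6], Theorem 2 also gives the same ratio for dominating set in graphs of maximum degree $d$, in time $O(d+\mathrm{polylog}\,n)$ per edge update.

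**What remains open.** We do not improve on $O(f\log n)$ when $f$ lies between $\log^{1/6}n$ and a polylogarithm of $n$. Theorem 2 is randomized and gives no recourse bound. As in [SUZ24], its cover is a union of lists that are replaced by switching pointers.

### Techniques and credit

Theorem 1 uses the primal-dual framework of [BHI15, BK19]. Its "debts" are a form of the dead weight of [BHNW21]. Giving a new element a weight $\mathrm{poly}(f)$ times smaller than those around it is an idea from [BSZ25]. Maximum-priority repairs, analyzed with one potential per threshold, also appear in [PS26]. Our main addition is an invariant under which any single debt can be repaid in bounded time.

Theorem 2 uses the logarithmic method [BS80] with background rebuilding, as in [BHNW21, SUZ24]. Each element still takes part in many rebuilds, but a rebuild reads only a small fraction of its $f$ sets. Sampling has been used for static sublinear set cover [IMRVY18, GMRV20]. There, even verifying a cover is expensive [IMRVY18]. We avoid this obstacle with $O(f+\mathrm{polylog}\,n)$ preprocessing per element.

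### Conventions

We use a word RAM whose words hold $n,m,C,1/\varepsilon$ and the update counter. Most significant bits and fieldwise comparisons of packed words take constant time [FW93]. Space and initialization time are polynomial. "With high probability" (w.h.p.) means with probability $1-n^{-c}$ for any fixed $c$.

Let $\mathrm{OPT}$ be the current optimum, and let $b_e$ be the cost of the cheapest set containing $e$. Then $b_e\le\mathrm{OPT}$ for every live $e$. Covering $e$ by a *singleton* means buying that set for $e$ alone. A set bought several times is paid for each time. An element that the adversary deletes and reinserts counts as new.

## 2. Proof of Theorem 1

Notation in this section is local to it. Assume that $1/\varepsilon\ge4$ is an integer. It suffices to prove ratio $(1+O(\varepsilon))f$. Let $\beta$ be the least power of two exceeding $8f^2$, and put $\gamma=\varepsilon/f$ and $K=\beta/\gamma$.

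### 2.1 State

Each element $e$ is split into $K$ *tokens*, which lie in the same sets as $e$. The weight $w_x$ of a token $x$ is an integer power of $\beta$. It is at most $\mathrm{top}(x)$, the largest such power not exceeding $\gamma b_e$. Thus $w_x\le\gamma c_s$ whenever $x\in s$.

Write $w(X)$ for the total weight of the tokens in $X$. A set $s$ is *full* if $w(s)\ge c_s$.

Each set $s$ *holds* a collection $H_s$ of its tokens and has a counter $q_s$. A token may be held by several sets. Let $h_s$ be the largest weight in $s$, or $0$ if there is none. Let $l_s$ be the smallest weight in $H_s$, or $\infty$ if $H_s$ is empty. We also keep a multiset of *debts*, which are pairs $(s,u)$ of a set and a size.

The output is $\{s:H_s\ne\emptyset\}$. We maintain three invariants.

* **(I1)** Every token has its top weight or is held by some set.
* **(I2)** $H_s$ contains every token of $s$ heavier than $l_s$, and $h_s\le\beta l_s$.
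* **(I3)** If $s$ is full, then $H_s=\{x\in s:w_x\ge h_s/\beta\}$. Otherwise $q_s=0$.

To *normalize* $s$ is to reset $H_s$ or $q_s$ so that (I3) holds. Given (I2), this can only enlarge $H_s$. Define
$$\mathrm{lim}(s)=\begin{cases}h_s/\beta&\text{if $s$ is full,}\\ \beta l_s&\text{otherwise,}\end{cases}
\qquad z(x)=\min\Big\{\mathrm{top}(x),\ \min_{s\ni x}\mathrm{lim}(s)\Big\}.$$

### 2.2 Operations

**Raise$(x)$** is called only when $z=z(x)>w_x$. A new token is treated as having weight $0$.

1. For each $s\ni x$, increment $q_s$ if $s$ is full, and put $x$ in $H_s$ if $l_s<z$.
2. Set $w_x=z$ and normalize all $s\ni x$.
3. While some $s\ni x$ has $q_s=\beta-1$, call Lower$(s)$.

**Lower$(s)$** takes a heaviest token $y$ of $s$, of weight $u$.

1. Set $q_s=0$ and $w_y=u/\beta$.
2. Remove $y$ from $H_{s'}$ for every $s'\ne s$.
3. For every $s'\ni y$, including $s$, create the debt $(s',u)$ and normalize $s'$.

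**Remove$(x)$** deletes the token $x$. For every $s\ni x$ it creates the debt $(s,w_x)$ and normalizes $s$.

**Repay** extracts a debt $(s,u)$ of maximum size, if there is one. It then repeats the following while $s$ is not full and $H_s\neq\emptyset$:

* Take a lightest $x\in H_s$. If $z(x)>w_x$, call Raise$(x)$. Otherwise *release* $x$, that is, remove it from $H_s$.

The loop is cut off after $2$ raises or $\beta/\varepsilon$ releases.

To insert or delete an element, we process its $K$ tokens one at a time. For each token we call Raise or Remove, and then call Repay $2f$ times.

### 2.3 Analysis

We regard the calls to Lower inside Raise as separate operations.

**Lemma 3.** Every operation preserves (I1)–(I3).

*Proof.* Normalization gives (I3) and preserves the other two invariants.

Consider a raise to weight $z$. In every $s\ni x$ we have $z\le\beta l_s$, and $x$ becomes held if $z>l_s$. This gives (I2). If $z<\mathrm{top}(x)$, some $s$ has $\mathrm{lim}(s)=z$. This set holds $x$, by normalization if it is full and by step 1 otherwise.

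After Lower$(s)$, the set $s$ holds all its tokens of weight at least $u/\beta$, including $y$. In any other set $s'\ni y$, the new weight $u/\beta$ is at most $l_{s'}$ by (I2), so $y$ need not be held there.

Removals and releases clearly preserve (I2). Suppose a released token $x$ is below its top weight. Then $\mathrm{lim}(s')\le w_x$ for some $s'\ni x$, and $s'\neq s$ because $\mathrm{lim}(s)=\beta w_x$. The set $s'$ holds $x$, by (I3) if it is full and by (I2) otherwise. ∎

**Lemma 4.** At all times $w(s)\le(1+2\gamma)c_s$.

*Proof.* Since $q_s<\beta$ and $h_s\le\gamma c_s$, it suffices to show
$$w(s)\le(1+\gamma)c_s+q_sh_s/\beta.$$
This holds when $s$ is not full and when it has just become full. Now let $s$ be full.

A raise adds at most $h_s/\beta$, leaves $h_s$ unchanged and increments $q_s$. Lowering or removing a token lighter than $h_s$ only decreases the left side. Lowering or removing a token of weight $h_s$ decreases $w(s)$ by at least $(\beta-1)h_s/\beta\ge q_sh_s/\beta$, which leaves $w(s)\le(1+\gamma)c_s$. ∎

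**Lemma 5.** Outside calls to Repay, every $s$ with $H_s\ne\emptyset$ satisfies
$$\sigma_s:=w(s)-\varepsilon w(H_s)+\sum_{\text{debts }(s,u)}\min\{u,\beta l_s\}\ \ge\ (1-\varepsilon)c_s.$$

*Proof.* The inequality holds whenever $s$ is full, and $H_s$ becomes nonempty only when $s$ is full.

It also holds just after $s$ stops being full. At that moment a token of weight $u\le\beta l_s$ has been lowered or removed, and the debt $(s,u)$ has been created. So $\sigma_s\ge(1-\varepsilon)(c_s-u)+u$.

While $s$ is not full, $l_s$ never decreases, and $\sigma_s$ changes as follows.

* Raising a token of $s$ to weight $z$ adds at least $z(1-1/\beta-\varepsilon)\ge z/2$.
* Lowering or removing a token of weight $u$ subtracts at most $u$. The new debt adds $u$, by (I2).
* A release from $H_s$ adds at least $\varepsilon l_s$.
* Extracting a debt of $s$ subtracts at most $\beta l_s$.

In the loop that follows an extraction, every raise is to weight $\beta l_s$. Hence two raises, or $\beta/\varepsilon$ releases, recover the loss. If $s$ becomes full during the loop, the inequality is restored at that moment. If $H_s$ becomes empty, there is nothing to prove. ∎

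Let $D(s)$ be the total size of the debts of $s$.

**Lemma 6.** After each update, $\sum_sD(s)\le2\varepsilon\sum_s(w(s)+D(s))$.

*Proof.* For $u>0$, let $N_u$ be the number of debts of size at least $u$, and put
$$\Phi_u=N_u+f\sum_{s:\ \gamma c_s\ge u}\left(\frac{q_s}{\beta-1}-\frac{w(s)+D(s)}{c_s}\right).$$
Each summand is nonpositive, because $q_s>0$ only if $s$ is full. So $N_u=0$ implies $\Phi_u\le0$.

The operations change $\Phi_u$ as follows.

* A raise adds at most $f^2/(\beta-1)\le1/8$.
* A removal adds at most $f$.
* Lower$(s)$ adds nothing. It decreases no value $w(s')+D(s')$. If its at most $f$ new debts count in $N_u$, then $\gamma c_s\ge u$, and resetting $q_s$ subtracts $f$.
* Extracting a debt adds at most $f\gamma\le1/4$ to the second term. If $N_u\ge1$, it also decreases $N_u$ by one, because the debt has maximum size.

Thus Repay decreases $\Phi_u$ by at least $1/2$ if $N_u\ge1$, and otherwise leaves $\Phi_u\le1/2$. By induction, $\Phi_u\le1/2$ after each group of $2f$ calls. Since $N_u$ is an integer,
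$$N_u\le2f\sum_{s:\ \gamma c_s\ge u}\frac{w(s)+D(s)}{c_s}.$$
Integrate over $u>0$ and use $f\gamma=\varepsilon$. ∎

**Feasibility and ratio.** If some token of $e$ is held, then $e$ is covered. Otherwise, by (I1), all $K$ tokens of $e$ have weight above $\gamma b_e/\beta$. The cheapest set of $e$ is then full, so it is in the output.

Let $Y$ be the total token weight. By Lemma 4, the weights divided by $1+2\gamma$ form a fractional packing, so $Y\le(1+2\gamma)\mathrm{OPT}$. By Lemmas 5 and 6, the output costs at most
$$\frac{\sum_s(w(s)+D(s))}{1-\varepsilon}\le\frac{fY}{(1-\varepsilon)(1-2\varepsilon)}\le(1+O(\varepsilon))f\cdot\mathrm{OPT}.$$

**Implementation.** A full set has $h_s\ge1/(Kn)$, so all weights lie in $[1/(\beta Kn),C]$. A bitmask over the possible weights therefore fits in $O(1)$ words.

Each set keeps its tokens in a doubly linked list sorted by weight. It also keeps pointers to both ends of every weight class and a bitmask of the nonempty classes. By (I2), $H_s$ can be kept as a suffix of this list, given by one pointer. A token whose weight changes is linked at the back of its new class if it is held, and at the front otherwise. Debts are kept in buckets by size, again with a bitmask.

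All work on one set, including normalization, now takes $O(1)$ time. A release takes $O(f)$ time and changes the output by at most one set. A raise together with its calls to Lower takes $O(f^2)$ time. So Repay takes $O(f^3/\varepsilon)$ time and changes the output by $O(f^2)$ sets. An update makes $2fK=O(f^4/\varepsilon)$ such calls. This proves Theorem 1. ∎

## 3. A store with sublinear rebuilds

From now on $1/\varepsilon\ge4$ is a fixed integer, constants may depend on $\varepsilon$, and $n$ is large. Until §4.4 we assume $C\le n^2$.

The main component of Theorem 2 is a data structure that we call a *store*. It competes with covers that consist of few sets together with singletons. Section 4 shows how to make such covers nearly optimal.

### 3.1 The guarantee

A store holds at most $M$ elements, each with $b_e\le P$. It runs in *steps*. In one step:

1. the user deletes at most one element;
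2. the store *expels* at most 66 elements, handing them back to the user;
3. the user inserts at most $A$ elements, where $A$ is a constant.

There are two further parameters, $R\ge\log n$ and a power of two $T$. All of $M,P,R,T$ are $n^{O(1)}$. Let $\Lambda$ be the least power of two that is at least $\log^3R$, and put
$$B=\Lambda^{1/\varepsilon},\qquad D=B^5.$$
We require $T\ge\max\{M/R,\ B^5\log^2n\}$. Define
$$T_j=TB^j,\qquad r_j=T_j/\Lambda,\qquad N_j=2AT_{j+1}.$$
Note that $N_j/r_j=2AB\Lambda\le B^2$. Let $L\ge0$ be least with $T_L\ge M$. Then $L\le1+\log_BR=O(\log n/\log\log n)$.

For a collection $V$ of elements, let $\Gamma_j(V)$ be the least cost of covering all but at most $r_j/8$ elements of $V$ with **at most $r_j/(8D)$ sets and any number of singletons**.

A stored element is *fresh* if it was inserted in the last $2T$ steps.

**Proposition 7.** A store can be run in $O(f+(B\log n)^{O(1)})$ worst-case time per step. It maintains $L$ *layers*, each a list of sets of total cost $O(MP)$. Together the layers cover all stored elements that are not fresh.

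After each step and for each $j<L$, there is a collection $V_j$ of elements with the following properties.

* Each element of $V_j$ was inserted in the last $2T_{j+1}$ steps, so $|V_j|\le N_j$.
* Each element of $V_j$ was in the store $r_j/16$ steps ago.
* W.h.p., layer $j$ costs at most $\alpha\,\Gamma_j(V_j)+O(MP/R)$, where $\alpha=(1+O(\varepsilon))\ln B$.

Here and below, the constant in $1+O(\varepsilon)$ is absolute.

### 3.2 Preprocessing an insertion

Each insertion writes a *record* of the element, stamped with the step number. The record is *current* until the element is deleted or expelled. An *incidence* $(e,s)$ is a record together with a set containing it. Each set keeps its incidences in an array, in the order of writing. A circular array suffices, since we only ever read the last $3T_L$ steps.

For $j<L$, a *$j$-block* is an interval of stamps $[kT_{j+1},(k+1)T_{j+1})$. Let $\mathrm{rank}_j(e,s)$ be the number of earlier incidences of $s$ in the same $j$-block.

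A set chosen by the greedy algorithm may contain a huge number of elements that are already covered, and we cannot afford to read them all. We will read incidences of low rank from the set's array. Incidences of high rank will be reached through short lists kept by the records.

**Lemma 8.** Let $q\ge1$. When a record $e$ is written, we can compute the following for all $j<L$, in total time $O(f+q\log^{O(1)}n)$.

* For every $s\ni e$, a *heat* $\chi_j(e,s)$ satisfying
$$\frac{\mathrm{rank}_j(e,s)-2L}{2c_s}\le\chi_j(e,s)\le\frac{\mathrm{rank}_j(e,s)}{c_s}.$$
* A *short list* of $q$ sets $s\ni e$ of largest heat $\chi_j(e,s)$, or of all sets containing $e$ if there are fewer.

*Proof.* Heats will be zero or powers of two, so they take $O(\log n)$ values. Since $L=O(\log n/\log\log n)$, a vector of $L$ heats fits in $O(1)$ words. Each set keeps one such vector and $L$ counters.

When an incidence of $s$ is written, we first zero the heats of those $j$ whose block has changed since the previous incidence of $s$. The required mask is determined by the highest bit in which the two stamps differ.

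We then visit one index $j$, in cyclic order. If its previous visit was in the same $j$-block, we add $L$ to counter $j$. Otherwise we set the counter to zero. We set heat $j$ to the counter divided by $c_s$, rounded down to a power of two or to zero. Finally we copy the vector to the incidence.

This takes $O(1)$ time. The count behind a heat misses fewer than $L$ incidences before the first visit in the block, and fewer than $L$ since the last visit. This gives the stated bounds.

For the short lists, scan the sets of $e$. For each $j$, keep the best $q$ sets so far, bucketed by heat, and keep the $L$ minima in a packed vector. One packed comparison tells us whether the next set beats any minimum. Only then do we spend polylogarithmic time on replacements. Each replacement increases the heat in one of $Lq$ positions, so there are $O(Lq\log n)$ replacements. ∎

We use $q=\lceil\sqrt f\,\rceil B^4\lceil\log n\rceil$. By the AM–GM inequality,
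$$q\,(B\log n)^{O(1)}\le f+(B\log n)^{O(1)}.\tag{1}$$

### 3.3 Computing a partial cover

We need one tail bound.

**Lemma 9.** Let events $E_1,E_2,\dots$ be revealed in order. Suppose numbers $u_i\ge D$ and $0\le\omega_i\le u_i$ are determined before $E_i$ is revealed. Suppose also that $\Pr[E_i\mid\text{past}]\le e^{-2\lambda u_i}$ for some $\lambda>0$, and that always $\sum_i\omega_i\le Y$. Then
$$\Pr\Big[\sum_i\omega_i\mathbf 1_{E_i}>e^{-\lambda D}Y+x\Big]\le e^{-\lambda x}.$$

*Proof.* We have
$$\mathbb E\big[e^{\lambda\omega_i\mathbf 1_{E_i}}\mid\text{past}\big]\le1+\lambda\omega_ie^{\lambda\omega_i-2\lambda u_i}\le\exp(\lambda\omega_ie^{-\lambda D}).$$
Apply Markov's inequality to the resulting supermartingale. ∎

**Lemma 10.** Let $I$ be an interval of past stamps that starts at a $j$-block boundary and has length at most $2T_{j+1}$. Let $V$ be a collection of at most $M$ records with stamps in $I$.

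In time $O(N_j(f/B^3+q)\log R)$ we can compute sets of total cost $O(MP)$, and a list of at most $r_j$ *leftover* records, such that the sets cover the rest of $V$. W.h.p. their cost is at most
$$(1+O(\varepsilon))\ln B\cdot\Gamma_j(V)+2MP/R.$$

*Proof.* We drop the index $j$ and write $\Gamma=\Gamma_j(V)$. Put $p=B^{-3}$. Let $d_s$ be the number of incidences of $s$ in $I$, so that $\sum_sd_s\le Nf$.

**The routine.** We make passes with prices $\pi=(1+\varepsilon)^iP/R$ for $i=0,1,\dots$. We stop after the first pass that leaves at most $r$ records of $V$ unmarked. These records are the leftovers.

In the pass with price $\pi$, put $g_s=\max\{c_s/\pi,D\}$. Call a record $e$ *visible* to a set $s\ni e$ if $\chi(e,s)<q/\pi$ or $s$ is on the short list of $e$. The pass proceeds as follows.

1. Cover each unmarked $e$ with $b_e\le\pi$ by a singleton, and mark it.
2. Draw two independent samples. Each contains every incidence of $V$ independently with probability $p$.
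3. Go through the sets $s$ that occur in the first sample.
   * *Test* $s$: count its incidences in the second sample whose records are visible to $s$ and currently unmarked.
   * If the count is at least $(1-\varepsilon)pg_s$, *scan* $s$: list all unmarked records of $V$ that are visible to it.
   * If the scan finds at least $(1-2\varepsilon)g_s$ records, buy $s$ and mark them. Otherwise the scan is *futile*.

Once $\pi\ge P$, step 1 marks everything, so there are $O(\log R)$ passes. A pass pays at most $\pi/(1-2\varepsilon)$ per record it marks, so the total cost is $O(MP)$. If the routine exceeds its time bound, we abort it and cover all of $V$ by singletons.

**Probabilistic setup.** We apply Lemma 9 with $\lambda=B^{-4}$ and $x=r/32$. Then $\lambda x\ge\log^2n$. The factor $\eta=e^{-\lambda D}=e^{-B}$ satisfies $\eta N\le r/32$ and $\eta\log n\le p$.

Condition on the first sample, which fixes the order of the sets. When $s$ is tested, its coins in the second sample are independent of everything so far. Let $u$ be the number of unmarked records visible to $s$ at that moment. Chernoff bounds give:

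* if $u\ge g_s$, the test fails with probability at most $e^{-\varepsilon^2pu/2}\le e^{-2\lambda u}$;
* if $u<(1-2\varepsilon)g_s$, the test passes with probability at most $e^{-\varepsilon^2pg_s/3}\le e^{-2\lambda g_s}$.

**Time of a pass.** We generate the samples by skipping geometrically distributed gaps. Gaps truncated at $1/p$ can be drawn in constant time from an alias table, with negligible statistical error. So sampling and testing take $O(pNf+N)$ time w.h.p. Inverting and reading the short lists takes $O(Nq)$ time.

An incidence of heat below $q/\pi$ has rank below $2qc_s/\pi+2L$. All such incidences of $s$ therefore lie in two block prefixes of its array, which we locate by binary search. Apart from the short lists, a scan thus takes time
$$O(\log n+\min\{qg_s,d_s\})=O(q\omega_s),\qquad\text{where }\omega_s=\min\{g_s,\ d_s\log n/q\}.$$
A successful scan marks at least $g_s/2$ records, so these scans take $O(Nq)$ time in total. By Lemma 9 with $Y=Nf\log n/q$, the futile scans take $O(\eta Nf\log n+qr)$ time w.h.p. Hence a pass takes $O(pNf+Nq)$ time w.h.p.

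**Progress of a pass.** We claim that w.h.p., after the pass with price $\pi$,
$$\#\{\text{unmarked records}\}\le\Gamma/\pi+r/2.\tag{2}$$

Fix a solution attaining $\Gamma$. Let its sets cost $\Gamma'$ and its singletons cost $\Gamma''$. It omits at most $r/8$ records. At most $\Gamma''/\pi$ of the records it covers by singletons survive step 1.

Every other record $e$ is covered by one of its sets, say $s(e)$, and distributes one unit of charge. If $e$ is visible to $s(e)$, it charges $s(e)$ *directly*. Otherwise its short list consists of $q$ sets of heat at least $q/\pi$, and it charges $1/q$ to each of them *indirectly*. In both cases, $e$ charges only sets to which it is visible. We bound the total charge of the records that remain unmarked.

Call a set $s$ *missed* if at least $g_s$ records visible to it remain unmarked after the pass. This can happen in two ways.

* The set is absent from the first sample, although it contains $u\ge D$ records of $V$. This has probability at most $e^{-pu}$.
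* The set fails its test while $u\ge g_s$ unmarked records are visible to it.

Apply Lemma 9 to each case, with $\omega$ the charge that these $u$ records give to $s$ and with $Y=N$. W.h.p., missed sets receive at most $2(\eta N+r/32)\le r/8$ from the records that remain unmarked.

Now consider the sets that are not missed. Their direct charge is at most the sum of $g_s$ over the at most $r/(8D)$ sets of the solution. This sum is at most $\Gamma'/\pi+r/8$.

If $s$ is charged indirectly by a record $e$ that remains unmarked, then $d_s\ge qc_s/\pi$ and $c_s\ge b_e>\pi$. Hence $g_s\le Dd_s/q$. If such a set is not missed, its indirect charge is less than $g_s/q$. The total indirect charge on these sets is therefore at most $DNf/q^2\le r/8$.

Adding these bounds proves (2).

**Cost.** The first pass costs at most $2MP/R$. A later pass starts with $u>r$ unmarked records. By (2) for the preceding pass, its price is at most $(1+\varepsilon)\Gamma/(u-r/2)$.

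If a record is marked when $k$ records remain unmarked, its pass has $u\ge\max\{k,r\}$. So the later passes cost at most
$$\frac{1+\varepsilon}{1-2\varepsilon}\sum_{k=1}^N\frac{\Gamma}{\max\{k,r\}-r/2}\le\frac{1+\varepsilon}{1-2\varepsilon}\Big(2+\ln\frac{2N}r\Big)\Gamma.$$
Finally, $\ln(2N/r)=(1+\varepsilon)\ln B+O(1)$. ∎

### 3.4 Proof of Proposition 7

**Layers.** Put $\tau_j(t)=(\lfloor t/T_j\rfloor-1)T_j$. After step $t$, layer $j$ must cover the current records with stamps in
$$I_j(t)=[\tau_{j+1}(t),\tau_j(t)).$$
Records with stamp at least $\tau_0(t)$ are fresh. In every step the store expels its oldest element, so all current stamps exceed $t-M\ge\tau_L(t)$. Thus every stored element that is not fresh belongs to a layer.

The interval $I_j(t)$ is constant during each *epoch* $[kT_j,(k+1)T_j)$. It ends at least $T_j$ steps before $t$. We divide each epoch into *rounds* of $r_j/32$ steps, and prepare each round during the preceding one.

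**Preparing a round.** In the first half of the preceding round, we collect the current records $V_j$ of the relevant interval and run Lemma 10 on them, spreading the work evenly. We *accept* the result in two cases:

* the round being prepared is the first of its epoch; or
* the cover now in use costs more than $(1+\varepsilon)\cdot(\text{new cost})+MP/R$.

If we accept, we expel the leftovers that are still current during the second half, and switch to the new cover when the round begins. Otherwise we keep the old cover. It remains valid, because within an epoch the layer only loses records.

In both cases, Lemma 10 gives the cost bound of the proposition. The records of $V_j$ were current two rounds ago, that is, $r_j/16$ steps ago. The input of the routine is fixed before it draws any coins, so the adversary's adaptivity does not affect Lemma 10.

**Expulsions finish on time.** Within an epoch, each acceptance after the first divides a cost exceeding $MP/R$ by at least $1+\varepsilon$. So an epoch has at most $S=O(\log R)$ acceptances. This is the purpose of the acceptance rule: rebuilds are frequent, but few of them expel anything.

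We allow 65 expulsions of leftovers per step, with priority to lower layers. Layer $j$ has $\ell=r_j/64$ steps in which to expel at most $r_j$ records. For $i<j$ we have $T_i\le\ell$, so in these steps layer $i$ makes at most
$$(\ell/T_i+2)Sr_i\le3S\ell/\Lambda$$
expulsions. Since $3LS\le\Lambda$, all lower layers together make at most $\ell$. This leaves $64\ell=r_j$ expulsions for layer $j$.

**Time.** Since $N_j/r_j\le B^2$, the rebuilds of all layers take
$$O\big(LB^2(f/B^3+q)\log R\big)=O(f+B^3q)$$
time per step. Together with Lemma 8 and (1), this proves the proposition. ∎

## 4. Proof of Theorem 2

The *main store* has $M=n$, $P=C$, $R=nC$ and $T=B^6$. It takes one step per update. In this section, unprimed symbols such as $B$, $L$ and $\alpha$ refer to it. Note that $\log^{12}n\le B\le\log^{O(1/\varepsilon)}n$.

Elements will enter the main store in long runs, each contained in a single set that is cheap per element. This will make $\Gamma_j$ essentially at most $\mathrm{OPT}$. Elements waiting for such a run are kept in pools.

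### 4.1 Pools

Let $\rho$ be the least power of two that is at least $\sqrt{\log n}$. Let $W$ be the least power of $\rho$ that is at least $B^{10}$, and put $h=2\log_\rho W=O(1)$.

For $b=1,W,W^2,\dots$, *class $b$* consists of the elements with $b\le b_e<bW$. There are $J\le1+\log_WC$ classes.

Each class has *pools* $Q_0,\dots,Q_{h-1}$ and prices $\pi_i=bW\rho^{-i}$. Thus $\pi_0=bW$ and $\pi_h=b/W$. We write $Q_h$ for the main store. Every live element is in exactly one pool or in the main store.

Pool $Q_i$ has a *worker*, which makes *moves*. If the worker has no job when a move begins, it looks for a set $s$ with
$$|s\cap Q_i|\ge g:=\lceil c_s/\pi_{i+1}\rceil.$$
If there is none, the move is *idle*. Otherwise the worker starts a *job* of *length* $g$, consisting of this move and the next $g-1$. Each move of the job transfers one element of $s\cap Q_i$ to $Q_{i+1}$, or does nothing if there is no such element. The set of a job costs at most $g\pi_{i+1}$.

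A class performs one *tick* whenever one of its elements is inserted, deleted, or expelled from the main store:

1. An inserted or expelled element enters $Q_0$. A deleted element is removed.
2. For $1\le i<h$, the two elements that have been in $Q_i$ longest return to $Q_0$, or all of them if there are fewer.
3. For $i=0,\dots,h-1$, worker $i$ makes $2h+i$ moves.

In each tick, fewer elements enter $Q_i$ than worker $i$ makes moves. An update causes at most 67 ticks, so we may take $A=201h$.

For each pool we keep the lists $s\cap Q_i$, their sizes, and a list of the sets that reach their threshold. A tick then takes $O(f)$ time, excluding work in the store.

The *pool cover* of a class covers $Q_0$ by singletons. For $1\le i<h$, it covers $Q_i$ by the cheaper of two options: singletons, or the sets of the jobs that delivered the present elements of $Q_i$.

**Lemma 11.** Fix a class, and let the present moment be the end of an update. Put $\mu_i=\mathrm{OPT}/\pi_i$. For a moment $\theta$ up to the present, let $\delta(\theta)$ be the number of deletions in the class since $\theta$. Then for $i<h$:

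* **(a)** At moment $\theta$, we had $|Q_i|\le\mu_{i+1}+\delta(\theta)+O(1)$.
* **(b)** A job of worker $i$ that made a move at moment $\theta$ has length at most $2\mu_{i+1}+2\delta(\theta)+O(1)$.
* **(c)** The pool cover costs $O(\rho)\,\mathrm{OPT}$.

*Proof.* (a) Let $\theta'\le\theta$ be the last idle move of worker $i$, or the start of the execution. At $\theta'$, every set $s$ had fewer than $c_s/\pi_{i+1}$ elements in $Q_i$. The present optimum covers those elements of the pool that are still live. So at $\theta'$ we had $|Q_i|\le\mu_{i+1}+\delta(\theta')$.

A job starts with enough elements for all its moves. So the number of its moves that do nothing is at most the number of elements that leave $Q_i$ by other means during the job. Between $\theta'$ and $\theta$, there are therefore at least as many departures from $Q_i$ as moves.

Up to an additive constant, the pool has thus shrunk by at least the number of ticks between $\theta'$ and $\theta$. This number is at least $\delta(\theta')-\delta(\theta)$, which proves (a).

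(b) The length $g$ is at most the size of the pool when the job started. At most $g/2+O(1)$ ticks separate that moment from $\theta$. By (a), $g\le\mu_{i+1}+g/2+\delta(\theta)+O(1)$.

(c) If $i=0$ or $\pi_i\ge\mathrm{OPT}$, each singleton costs at most $\min\{\pi_i,\mathrm{OPT}\}$. By (a), the singletons for $Q_i$ cost $O(\rho)\,\mathrm{OPT}$.

Otherwise $\mu_i\ge1$. Suppose the oldest element of $Q_i$ entered it $k$ ticks ago. Each later tick removed two elements that were ahead of it. By (a), $2k\le\mu_{i+1}+k+O(1)$.

The jobs that delivered the present elements all made a move during these ticks, and all but the first and the last lie entirely within them. By (b), their total length is $O(k+\mu_i)=O(\mu_{i+1})$. Their sets cost $O(\mu_{i+1}\pi_i)=O(\rho)\,\mathrm{OPT}$. ∎

### 4.2 The cost of the main store

We cover the fresh elements of the main store as follows. For each class with a live element, we take the sets of those jobs of worker $h-1$ that made a move in the last $2T$ updates.

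Such jobs have length at least $W>2AT$, so there are at most two per class. By Lemma 11(b) and $b\le\mathrm{OPT}$, each of their sets costs at most
$$\pi_h(2\mu_h+4T+O(1))=O(\mathrm{OPT}).$$
The fresh elements therefore cost $O(J)\,\mathrm{OPT}$.

**Lemma 12.** In the main store, $\sum_{j<L}\Gamma_j(V_j)\le(L+O(J))\,\mathrm{OPT}$.

*Proof.* Fix $j$. We construct a solution of the kind allowed in $\Gamma_j(V_j)$. It omits the at most $r_j/16$ elements of $V_j$ that are no longer live.

Each element of $V_j$ was delivered by a job of worker $h-1$ of its class that made a move in the last $2T_{j+1}$ updates. This window contains at most $N_j$ moves of such workers and at most $N_j$ deletions. In each class, all but two of these jobs lie entirely within the window. Call such a job *long* if its length exceeds $5N_j$, and *short* otherwise.

*Long jobs.* There are at most two per class. Lemma 11(b) gives $g\le2\mu_h+g/2$, so $g\le4\mu_h$. Hence the job's set costs at most $4\,\mathrm{OPT}$, and $N_jb\le W\cdot\mathrm{OPT}$.

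We cover the job's elements of $V_j$ by its set or by singletons, at cost at most $\min\{4\,\mathrm{OPT},N_jbW\}$. For a fixed class, sum this over all $j$ with $N_jb\le W\cdot\mathrm{OPT}$. The terms with $N_jbW\le\mathrm{OPT}$ form a geometric series, and there are $O(\log_BW)=O(1)$ other terms. So long jobs cost $O(J)\,\mathrm{OPT}$ over all layers together.

*Short jobs.* Their total length is at most $11JN_j$, so there are at most $11JN_j/W$ of them.

Assign each live element of $V_j$ to a set of the optimum that contains it. Put $\Delta=16B^7$. Buy the optimal sets with at least $\Delta$ assigned elements. There are at most $N_j/\Delta\le r_j/(16D)$ of these.

Every other optimal set divides its cost equally among its assigned elements, which we call *scattered*. A scattered element of class $b$ receives at least $b/\Delta$.

If a short job of length $g$ delivered at least $g\Delta/W$ scattered elements, buy its set. That set costs at most $gb/W$, so these elements pay for it. The sets bought in this part therefore cost at most $\mathrm{OPT}$ in total.

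We omit the remaining scattered elements of short jobs. There are at most $11JN_j\Delta/W\le r_j/16$ of them.

Altogether we omit at most $r_j/8$ elements. We buy at most $11JN_j/W+2J\le r_j/(16D)$ sets of jobs, and hence at most $r_j/(8D)$ sets in all. ∎

Since $B^L\le T_{L-1}<n$, we have $\alpha L\le(1+O(\varepsilon))\ln n$. Also $\alpha J=O(\log C+\log\log n)$ and $MP/R=1$.

We output the empty cover when no element is live, so assume $\mathrm{OPT}\ge1$. By Proposition 7, the elements of the main store are covered w.h.p. at cost at most
$$\big((1+O(\varepsilon))\ln n+O(\log C)+o(\log n)\big)\,\mathrm{OPT}.\tag{3}$$

For unit costs there is only one class, and its pool cover costs $o(\log n)\,\mathrm{OPT}$. This already proves Theorem 2 in that case.

### 4.3 Many cost classes

With many classes we cannot afford $O(\rho)\,\mathrm{OPT}$ for each. We therefore cover the pooled elements in a second way, using stores with a much smaller parameter $R$.

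Keep the pooled elements of class $b$ in an array without gaps, filling each hole with the last element. For $k\ge0$, *cell $k$* consists of the positions $[W^k,W^{k+1})$. It has its own store, with parameters
$$M'=W^{k+1},\qquad P'=bW,\qquad R'=W^4,\qquad T'=\max\{M'/R',W\}.$$
For these stores, $B'=(\log\log n)^{O(1)}$ and $\alpha'L'=O(\log W)$.

A cell's store takes a step whenever an element enters or leaves the cell. Its expelled elements are reinserted in the same step, and its fresh elements are covered by singletons. The *cell cover* of a class is the union of the covers of its nonempty cells.

For each class, we output the cheaper of the pool cover and the cell cover.

**Lemma 13.** W.h.p., these covers cost $(O(\log C)+o(\log n))\,\mathrm{OPT}$ in total.

*Proof.* At most three nonempty classes have $b>\mathrm{OPT}/W^3$. By Lemma 11(c), they cost $O(\rho)\,\mathrm{OPT}$. For the other classes we bound the cell cover.

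By Lemma 11(a), a nonempty cell has $W^k=O(W\cdot\mathrm{OPT}/b)$. Hence $M'P'=O(W^3\,\mathrm{OPT})$. Each of the following is then $O((L'+1)\,\mathrm{OPT}/W)$:

* the cost of its fresh elements, which is $O(T'P')=O(M'P'/R'+bW^2)$;
* the additive terms $O(L'M'P'/R')$ in Proposition 7;
* the entire cost of its layers, if $M'P'\le\mathrm{OPT}/W$.

There are $O(\log^2n)$ cells, so these contributions sum to $O(\mathrm{OPT})$. It remains to bound the terms $\alpha'\Gamma'_j(V_j)$ for the nonempty cells with $M'P'>\mathrm{OPT}/W$. There are $O(1)$ such cells per class.

Consider layer $j$ of such a cell. All but $r'_j/16$ elements of $V_j$ are still in the cell, and so are live. Assign them to optimal sets. Put $\Delta'=8B'^7$, and buy the optimal sets with at least $\Delta'$ assigned elements. There are at most $r'_j/(8D')$ of these. Cover the other assigned elements by singletons. This shows
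$$\Gamma'_j(V_j)\le\mathrm{OPT}+\Delta'\sum_{s\text{ optimal},\ c_s\ge b}\min\{c_s,bW\}.$$

For a fixed set $s$, the sum of $\min\{c_s,bW\}$ over all classes $b\le c_s$ is at most $3c_s$. Summing over layers, cells and classes, the remaining cost is therefore
$$O(\log W)\,(J+\Delta')\,\mathrm{OPT}=\big(O(\log C)+(\log\log n)^{O(1)}\big)\,\mathrm{OPT}.\qquad∎$$

### 4.4 Completing the proof

An update causes one step of the main store, $O(1)$ ticks and $O(1)$ steps of cell stores. It therefore takes $O(f+\log^{O(1/\varepsilon)}n)$ time in the worst case. The output is always a valid cover.

A polynomially long update sequence causes polynomially many calls to Lemma 10, and w.h.p. all of them succeed. Adding (3) and Lemma 13 and rescaling $\varepsilon$ gives ratio $(1+\varepsilon)\ln n+O(\log C)$ when $C\le n^2$.

For $C>n^2$ we use a simple form of the windowing idea of [SUZ24]. Let group $k$ consist of the elements with $n^k\le b_e<n^{k+1}$, and run a separate copy of the algorithm on each group. An update affects only one copy.

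The optimum of group $k$ is at most $n^{k+2}$, so its copy can ignore all more expensive sets. Dividing the remaining costs by $n^k$ and rounding up gives integers in $[1,n^2]$, and loses at most a factor of two.

Let $k$ be the highest nonempty group. Then $\mathrm{OPT}\ge n^k$, and the optima of the groups sum to at most
$$2\,\mathrm{OPT}+\sum_{i\le k-2}n^{i+2}\le4\,\mathrm{OPT}.$$
The union of the covers is therefore an $O(\log n)$-approximation. This proves Theorem 2. ∎
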